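\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\MB}{M_{\mathrm B}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\git}{/\!\!/}
\newcommand{\pf}{\noindent\textit{Proof: }}

\begin{document}

\title{A non-abelian weight-monodromy theorem}
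\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of the dual complex of a projective semi-stable log scheme, in any characteristic. We prove that exponentiating the logarithm of monodromy identifies unitary representations of $\Gamma$ carrying a Higgs field of top weight with all semisimple representations, and we compare the cohomology of the two sides. As an application, every irreducible component of a character variety of $\Gamma$, or of a cohomology jump locus, is rationally connected and has a Zariski dense set of unitary points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y$ be the special fiber of a connected projective strictly semi-stable scheme over a complete discrete valuation ring with algebraically closed residue field. We make no assumption on the characteristics. Recall that $Y$ is a log scheme over the standard log point. For a degeneration over a curve, Shuklin \cite{Sh} builds the limit motive out of this log scheme. He also lifts to it Steenbrink's monodromy filtration and the logarithm of monodromy $\nu$ \cite{St}. The basic property expected of $\nu$ is the \textit{weight-monodromy property}: its powers should identify opposite graded pieces of the limit cohomology. In this article we prove a non-abelian version of this property for the two extreme weights.

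Let $\Delta$ be the dual complex of $Y$ and $\Gamma:=\pi_1(\Delta)$. By \cite{Be}, $\Delta$ is a deformation retract of the Berkovich space of the generic fiber. In residue characteristic zero every smooth projective variety has such a model after a finite extension \cite{KKMS}. Both extreme weights make sense with coefficients in a local system $V$ on $\Delta$:
\begin{enumerate}
\item the weight zero part in degree $k$ is $H^k(\Delta,V)$;
\item the weight $2k$ part is the space $R^k(V)$ of \textit{residue forms}. These are the $k$-cocycles which define a numerically trivial $V$-valued divisor on each stratum of codimension $k-1$ (Definition \ref{D:res}).
\end{enumerate}
The map $\nu^k:R^k(V)\to H^k(\Delta,V)$ sends a cocycle to its class. For unitary $V$ it is an isomorphism because of the Hodge index theorem. For semisimple $V$ this fails already in rank one.

\begin{example}
Let $Y$ consist of two rational curves meeting in three points. Let $V$ be given by numbers $g_1,g_2,g_3\in\bC^*$, not all equal, on the three edges. Residue forms are the triples $(\beta_i)$ with $\sum\beta_i=\sum g_i^{-1}\beta_i=0$, and coboundaries are the triples $(ag_i-b)$. So $\nu$ has a kernel exactly when $(\sum g_i)(\sum g_i^{-1})=9$.
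\end{example}

The correct statement is non-linear. Let $G$ be a connected complex reductive group with a Cartan decomposition $G=\exp(\fp)K$. A \textit{Higgs pair} is a flat $K$-bundle $u$ on $\Delta$ together with a residue form $\theta\in R^1(\fp_u)$ whose values on the edges of each triangle commute. Let $\MD(G)$ be the space of isomorphism classes of Higgs pairs, and let $\MB(G):=\Hom(\Gamma,G)\git G$ be the character variety.

\begin{thm}\label{T:corr}
The rule which puts the element $\exp(\theta_e)u_e$ on each edge $e$ defines a homeomorphism
$$\exp(\nu):\MD(G)\overset{\sim}{\longrightarrow}\MB(G).$$
\end{thm}

In particular, each semisimple complex local system $V$ comes from a unitary local system $E$ with a hermitian Higgs field $\theta$. The next theorem replaces the weight-monodromy property for $V$.

\begin{thm}\label{T:coh}
Let $V$ be a semisimple local system with Higgs pair $(E,\theta)$, and let $k\geq0$.
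\begin{enumerate}
\item A weighted form of $\nu^k$ is an isomorphism
$$\{\beta\in R^k(\overline V^{\vee})\ |\ \theta\wedge\beta=0\}\overset{\sim}{\longrightarrow}H^k(\Delta,V).$$
\item The spaces $R^\bullet(E)\simeq H^\bullet(\Delta,E)$ form a complex with differential $\theta\wedge$, and
$$\dim H^k(\Delta,V)=\dim H^k(R^\bullet(E),\theta\wedge).$$
\end{enumerate}
\end{thm}

These are analogs of the theorems of Corlette and Simpson \cite{Co,Si} for compact K\"ahler manifolds. There is one important difference. Here the flow $\theta\mapsto z\theta$ extends to a morphism from an \textit{algebraic} torus to $\MB(G)$. So it controls the algebraic geometry of the character variety. By a \textit{jump locus} we mean the closed subset of $\MB(G)$ formed by the semisimple $\rho$ with $\dim H^k(\Delta,W_\rho)\geq m$, for fixed $k,m$ and a fixed algebraic representation $W$ of $G$. For $m=0$ this is the whole of $\MB(G)$.

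\begin{thm}\label{T:rc}
Let $Z$ be an irreducible component of $\MB(G)$, or of an intersection of jump loci.
\begin{enumerate}
\item The classes of homomorphisms $\Gamma\to K$ which lie in $Z$ are Zariski dense in $Z$.
\item Two general points of $Z$ lie in the image of a morphism $\Gm^d\to Z$. In particular, $Z$ is rationally connected.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:main}
\begin{enumerate}
\item $\Hom(\Gamma,K)/K$ is a strong deformation retract of $\MB(G)$.
\item An isolated point of $\MB(\mathrm{SL}_r)$ is unitary, and so are all its Galois conjugates.
\item For each semisimple $\rho:\Gamma\to G$ there is $\rho':\Gamma\to K$ with $\ker\rho'\subset\ker\rho$.
\end{enumerate}
\end{cor}

Note that the map to the log point is essential. Every finite simplicial complex is the dual complex of a projective normal crossing divisor \cite{Ko}, and every affine variety over $\bQ$ is an open subset of the character variety of a finitely presented group \cite{KM}. So for arbitrary normal crossing divisors nothing like Theorem \ref{T:rc} holds.

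Now, let us sketch the proofs. We choose a metric on $V$ at each vertex of $\Delta$ so that a weighted energy is minimal. The logarithms of the transition maps then form a matrix-valued divisor of degree zero on each component of $Y$. By the Hodge index theorem its square is non-positive. By the triple point formula the sum of these squares equals a sum over the triangles of $\Delta$. Each term of the latter sum is non-negative because $G/K$ has non-positive curvature. So all the terms vanish, and this gives Theorem \ref{T:corr}. For Theorem \ref{T:coh} we give each simplex a weight which is a divided difference of the exponential function. With this choice the self-intersection numbers of the strata can again be eliminated. The remaining terms have the right sign because the exponential of a bidiagonal matrix has non-negative minors. Finally, the flow joins each point of $Z$ to its image under an antiholomorphic involution, and the graph of this involution is Zariski dense in $Z\times Z$. This leads to Theorem \ref{T:rc}.

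Several ingredients come from earlier work. Positivity on the strata was used for the weight-monodromy property by Rapoport and Zink \cite{RZ} and by M. Saito \cite{Sa}. The closest work is that of Cartwright \cite{Ca1,Ca2}, who combined the triple point formula with the Hodge index theorem to study $H^1(\Delta,\bR)$ and to exclude certain dual complexes of surfaces. Summing local inequalities over links is Garland's method \cite{Ga}. Its non-linear form is due to Wang \cite{Wa} and to Izeki and Nayatani \cite{IN}, and it plays here the role of Siu's identity \cite{Siu}. For free groups, Corollary \ref{C:main}(1) was proved by Florentino and Lawton \cite{FL1}, who call groups with this property flawed \cite{FL2}. Theorem \ref{T:rc} for jump loci is modeled on the rank one theorem of Green and Lazarsfeld \cite{GL}.

Let us also state the limits of the result. We use only divisors on the strata, so we say nothing about the intermediate weights. In particular, we prove neither Deligne's weight-monodromy conjecture nor the conjecture of Green, Griffiths and Kerr discussed in \cite{Sh}.

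\section{Residue forms}

\subsection*{Semi-stable log schemes}
Let $Y$ be a connected projective variety of pure dimension $n\geq1$ with strict normal crossings, over an algebraically closed field. Let $Y_v$ be its components. The only thing we need from a semi-stable log structure is a collection of line bundles $L_v$ on $Y$ such that
\begin{equation}\label{F:log}
L_v|_{Y_{v'}}\simeq\cO_{Y_{v'}}(Y_v\cap Y_{v'})\ \text{ for }v'\neq v,\qquad\bigotimes_vL_v\simeq\cO_Y.
\end{equation}
For a special fiber we take $L_v=\cO(Y_v)|_Y$. All our results hold for any $Y$ with such a collection, smoothable or not.

The $j$-simplices $\sigma$ of $\Delta$ correspond to the connected components $Y_\sigma$ of the $(j+1)$-fold intersections of the $Y_v$. We write $\mu\succ\sigma$ if $\sigma$ is a facet of $\mu$. In this case $v_\mu$ denotes the vertex of $\mu$ which is not in $\sigma$. Let us fix an ample class $H$ and put
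$$w_\sigma:=(H^{n-j}\cdot Y_\sigma)>0,\qquad \ell_{\sigma,v}:=(L_v\cdot H^{n-j-1}\cdot Y_\sigma).$$
Here $j=\dim\sigma$, and the second number is defined for $j<n$ and $v\in\sigma$. Restricting (\ref{F:log}) to $Y_\sigma$ we get the \textit{triple point formula}
\begin{equation}\label{F:triple}
\sum_{v\in\sigma}\ell_{\sigma,v}+\sum_{\mu\succ\sigma}w_\mu=0.
\end{equation}

\subsection*{The extreme weights}
Let $V$ be a real or complex local system of finite rank on $\Delta$. We denote by $V_\sigma$ its sections over the closed simplex $\sigma$. Restriction identifies $V_\sigma$ with $V_\tau$ for each face $\tau$. Let $C^\bullet(V)$ be the complex of alternating simplicial cochains. If $\tau$ is an oriented face of a given simplex and $v$ is another vertex of that simplex, then $(v,\tau)$ denotes the face spanned by them, oriented with $v$ in the first place. Let $N^1$ denote real divisors modulo numerical equivalence.

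\begin{defn}\label{D:res}
A \textit{residue form} of degree $k$ is a cocycle $\beta\in C^k(V)$ such that for each oriented $(k-1)$-simplex $\tau$
\begin{equation}\label{F:res}
\sum_{\sigma\succ\tau}\beta(v_\sigma,\tau)\otimes[Y_\sigma]=0\quad\text{in }V_\tau\otimes_\bR N^1(Y_\tau).
\end{equation}
For $k=0$ this condition is empty. We denote the space of residue forms by $R^k(V)$.
\end{defn}

\begin{rem}
Let us explain the terminology. Let $Y^{(j)}$ be the disjoint union of the $j$-fold intersections. In the spectral sequence of the monodromy filtration both $E_1^{k,0}$ and $E_1^{-k,2k}$ are equal to $H^0(Y^{(k+1)})$ up to a twist, and $\nu^k$ is the identity between them up to sign \cite{St,RZ,Sh}. The row containing $E_1^{k,0}$ is the cochain complex of $\Delta$. The term $E_2^{-k,2k}$ is the kernel of the Gysin and restriction maps to $H^2(Y^{(k)})\oplus H^0(Y^{(k+2)})$. With coefficients in $V$ we get $H^k(\Delta,V)$ and $R^k(V)$. The proofs below use only Definition \ref{D:res}.
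\end{rem}

\begin{lem}\label{L:restr}
Let $\beta\in R^j(V)$ with $j\geq1$. Let $\sigma$ be a simplex of dimension less than $n$, and $\tau$ be an oriented $(j-1)$-dimensional face of $\sigma$. Then
$$\sum_{v\in\sigma,\,v\notin\tau}\ell_{\sigma,v}\,\beta(v,\tau)+\sum_{\mu\succ\sigma}w_\mu\,\beta(v_\mu,\tau)=0.$$
\end{lem}

\pf Let us restrict (\ref{F:res}) from $Y_\tau$ to $Y_\sigma$ and take the degree. Let $\eta\succ\tau$ have the new vertex $v$. If $\eta$ is a face of $\sigma$, then $Y_\eta$ is the connected component of $Y_v\cap Y_\tau$ which contains $Y_\sigma$. So its class restricts to $L_v$. If $v\in\sigma$ but $\eta$ is not a face of $\sigma$, then $Y_\eta$ is disjoint from $Y_\sigma$. If $v\notin\sigma$, then $Y_\eta$ meets $Y_\sigma$ transversally in the union of those $Y_\mu$, $\mu\succ\sigma$, for which $\eta$ is a face of $\mu$. $\square$

\subsection*{The Hodge index theorem}
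Let $D$ be a real divisor on a smooth connected projective variety of dimension $d\geq2$, and suppose that $D\cdot H^{d-1}=0$. Then $D^2\cdot H^{d-2}\leq0$, with equality only if $D$ is numerically trivial. This holds in any characteristic \cite[Exp. XIII, \S7]{SGA6}. We will use it in the following form.

\begin{lem}\label{L:index}
Let $1\leq k<n$ and let $\tau$ be a $(k-1)$-simplex. Let $b_\sigma$, $\sigma\succ\tau$, be vectors in a finite-dimensional Euclidean or hermitian space such that $\sum w_\sigma b_\sigma=0$. Put
$$Q_\tau:=\sum_{\sigma\succ\tau}\ell_{\sigma,v_\sigma}|b_\sigma|^2+\sum_\mu2w_\mu\,\mathrm{Re}\langle b_{\sigma},b_{\sigma'}\rangle.$$
Here $\mu$ runs over the $(k+1)$-simplices containing $\tau$, and $\sigma,\sigma'$ are the two facets of $\mu$ containing $\tau$. Then $Q_\tau\leq0$, with equality only if $\sum b_\sigma\otimes[Y_\sigma]=0$.
\end{lem}

\pf The normal bundle of $Y_\sigma$ in $Y_\tau$ is $L_{v_\sigma}$, and distinct $Y_\sigma$ meet transversally along the $Y_\mu$. Let us write $\sum b_\sigma\otimes[Y_\sigma]$ in a real orthonormal basis. Its coordinates are real divisors $D_i$ of degree zero on $Y_\tau$, and $Q_\tau=\sum_iD_i^2\cdot H^{n-k-1}$. $\square$

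For $k=n$ the stratum $Y_\tau$ is a curve. In this case $\sum w_\sigma b_\sigma=0$ already means that $\sum b_\sigma\otimes[Y_\sigma]=0$.

\section{From Higgs pairs to representations}

\subsection*{Cocycles and Higgs pairs}
Let us embed $G$ in $\mathrm{GL}_r(\bC)$ so that $K=G\cap\mathrm U(r)$ and $\fp$ consists of the hermitian matrices in the Lie algebra of $G$. We use the scalar product $\langle a,b\rangle=\mathrm{tr}(ab)$ on $\fp$. Then $G/K$ is a complete simply connected Riemannian manifold of non-positive curvature. If $o$ is its base point, then $d(o,\exp(a)o)=|a|$ for $a\in\fp$.

An oriented edge $e$ goes from $e_-$ to $e_+$, and $\bar e$ is the opposite edge. Let $Z^1(G)$ be the affine variety of families $(g_e)$ in $G$ such that $g_{\bar e}=g_e^{-1}$ and $g_{e_1}g_{e_2}g_{e_3}=1$ for the boundary $e_1e_2e_3$ of each triangle. Let $\Delta_0$ be the set of vertices. The group $G^{\Delta_0}$ acts by $g_e\mapsto h_{e_-}g_eh_{e_+}^{-1}$. Choosing a maximal tree we see that
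$$Z^1(G)\git G^{\Delta_0}=\MB(G),$$
and that closed orbits correspond to semisimple representations.

A \textit{Higgs pair} $(u,\theta)$ consists of $u\in Z^1(K)$ and $\theta\in R^1(\fp_u)$. We write $\theta_e\in\fp$ for the value of $\theta$ on $e$ in the fiber over $e_-$, and we require that $[\theta_e,\theta_{e'}]=0$ whenever $e,e'$ are two edges of a triangle with $e_-=e'_-$. The space $\MD(G)$ is the quotient of the space of Higgs pairs by $K^{\Delta_0}$. Transported to one vertex, the values of $\theta$ on the boundary of a triangle commute and have sum zero. Hence for each $z\in\bC$ we get a cocycle
\begin{equation}\label{F:flow}
g(z)_e:=\exp(z\theta_e)u_e.
\end{equation}

Conversely, let $g\in Z^1(G)$. Let us write its polar decomposition as $g_e=\exp(\theta_e)u_e$. Note that $u_{\bar e}=u_e^{-1}$ and $\theta_{\bar e}=-u_e^{-1}\theta_eu_e$. We will call $g$ \textit{harmonic} if for each vertex $v$
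\begin{equation}\label{F:harm}
\sum_{e_-=v}w_e\theta_e=0.
\end{equation}

\subsection*{Harmonic cocycles are Higgs pairs}
We need the following standard property of $G/K$.

\begin{lem}\label{L:emi}
For $a,b\in\fp$ we have $d(\exp(a)o,\exp(b)o)\geq|a-b|$, with equality only if $[a,b]=0$.
\end{lem}

\pf The differential of $c\mapsto\exp(c)o$ sends $\xi$ to a vector of the same length as $\sum_j\frac{(\mathrm{ad}\,c)^{2j}}{(2j+1)!}\xi$ \cite[Ch. IV, Theorem 4.1]{He}. The operator $(\mathrm{ad}\,c)^2$ is positive semidefinite on $\fp$. So this length is at least $|\xi|$, with equality only if $[c,\xi]=0$. Let us write the geodesic between the two points as $\exp(c(s))o$. Its length is at least the length of the path $c$, which is at least $|a-b|$. In the case of equality $c$ runs along the segment from $a$ to $b$ and $[c(s),c'(s)]=0$. Hence $[a,b]=0$. $\square$

\begin{prop}\label{P:siu}
A cocycle $g$ is harmonic if and only if its polar decomposition $(u,\theta)$ is a Higgs pair.
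\end{prop}

\pf For a Higgs pair, (\ref{F:harm}) is the degree of (\ref{F:res}). Now, suppose that $g$ is harmonic. For $n=1$ there are no triangles and (\ref{F:harm}) is the same as (\ref{F:res}). So let $n\geq2$.

Let $\mu$ be a triangle with boundary $e_1e_2e_3$. We take the indices modulo $3$ and put
$$\delta_\mu:=\sum_i\bigl(|\theta_{e_{i+1}}|^2-|\theta_{e_i}-\theta_{\bar e_{i-1}}|^2\bigr)=2\sum_i\langle\theta_{e_i},\theta_{\bar e_{i-1}}\rangle-\sum_i|\theta_{e_i}|^2.$$
Let $a=\theta_{e_1}$ and $b=\theta_{\bar e_3}$. The cocycle condition gives
\begin{equation}\label{F:g2}
g_{e_2}=u_{e_1}^{-1}\exp(-a)\exp(b)u_{e_3}^{-1}.
\end{equation}
So $|\theta_{e_2}|=d(\exp(a)o,\exp(b)o)$. The same applies at the other two vertices. By Lemma \ref{L:emi} we get $\delta_\mu\geq0$, and $\delta_\mu=0$ only if $[\theta_{e_i},\theta_{\bar e_{i-1}}]=0$ for all $i$.

Let us apply Lemma \ref{L:index} at each vertex $v$ to the vectors $\theta_e$ with $e_-=v$. In the sum of all $Q_v$ an unoriented edge $e$ contributes $(\ell_{e,e_-}+\ell_{e,e_+})|\theta_e|^2$. By (\ref{F:triple}) this equals $-\sum_{\mu\succ e}w_\mu|\theta_e|^2$. Hence
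$$0\geq\sum_vQ_v=\sum_\mu w_\mu\delta_\mu\geq0.$$
So all $Q_v$ and all $\delta_\mu$ vanish. The first fact gives (\ref{F:res}). The second gives the commutation relations. Then (\ref{F:g2}) and the uniqueness of the polar decomposition show that
$$u_{e_2}=u_{e_1}^{-1}u_{e_3}^{-1},\qquad u_{e_1}\theta_{e_2}u_{e_1}^{-1}=b-a.$$
These are the cocycle conditions for $u$ and for $\theta$. $\square$

\subsection*{Existence and uniqueness}
The next statement is proved in the same way as the theorem of Kempf and Ness \cite{KN}. Let us define the \textit{energy} $\cE(g):=\sum w_e|\theta_e|^2$, where the sum is over unoriented edges. It is a proper real-analytic function of $g$, invariant under $K^{\Delta_0}$.

\begin{prop}\label{P:kn}
\begin{enumerate}
\item The closure of the orbit of any $g$ contains a harmonic cocycle of energy at most $\cE(g)$.
\item Two harmonic cocycles in one orbit differ by an element of $K^{\Delta_0}$.
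\item The orbit of a harmonic cocycle is closed.
\end{enumerate}
\end{prop}

\pf For $\xi\in\fp^{\Delta_0}$ let $g^t:=\exp(-t\xi)\cdot g$. Then
$$\cE(g^t)=\sum w_e\,d\bigl(\exp(t\xi_{e_-})o,\ g_e\exp(t\xi_{e_+})o\bigr)^2.$$
The distance between two geodesics of $G/K$ is a convex function, so $\cE(g^t)$ is convex in $t$. Its derivative at $0$ is $-2\sum_v\langle\xi_v,\sum_{e_-=v}w_e\theta_e\rangle$. Hence the harmonic cocycles are the critical points of $\cE$ along the orbits. To get (1) it remains to minimize $\cE$ on the closure of the orbit.

Observe that if $\cE(g^t)$ is constant on an interval, then $g^t=g$ for all $t$. Indeed, $\cE(g^t)$ is then constant on $\bR$ by analyticity, so the matrices $g_e^t$ are bounded. But $g^t_e=\exp(tS)g_e$, where $S(x)=x\xi_{e_+}-\xi_{e_-}x$ is a self-adjoint operator on the space of matrices. Hence $S(g_e)=0$.

For (2) we may assume, by the Cartan decomposition, that the two cocycles are $g$ and $g^1$. Then the convex function $\cE(g^t)$ has zero derivative at $0$ and at $1$. So it is constant on $[0,1]$, and $g^1=g$.

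Finally, suppose that $g$ is harmonic and its orbit is not closed. By the Hilbert--Mumford criterion \cite[Theorem 4.2]{Bi} there is a cocharacter $\lambda$ of $G^{\Delta_0}$ such that $\lim_{z\to0}\lambda(z)g$ exists and lies outside the orbit. This property is preserved if we conjugate $\lambda$ by an element of its parabolic subgroup $P$. Since $G^{\Delta_0}=K^{\Delta_0}P$, we may assume that $\lambda(e^{-t})=\exp(-t\xi)$ with $\xi\in\fp^{\Delta_0}$. Then $\cE(g^t)$ is convex, has zero derivative at $0$, and is bounded for $t\geq0$. So it is constant for $t\geq0$ and $g^t=g$, a contradiction. $\square$

\medskip
\noindent\textit{Proof of Theorem \ref{T:corr}:} By Proposition \ref{P:siu} the polar decomposition identifies $\MD(G)$ with the space of harmonic cocycles modulo $K^{\Delta_0}$. By Proposition \ref{P:kn} the map to $\MB(G)$ is a continuous bijection. Each compact subset of an affine GIT quotient lies in the image of a compact set, because the Kempf--Ness set maps properly onto the quotient \cite{Sch}. So by Proposition \ref{P:kn}(1) the energy of the harmonic cocycles over a compact subset of $\MB(G)$ is bounded. Hence our bijection is proper, and so it is a homeomorphism. $\square$

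\section{Cohomology with semisimple coefficients}

\subsection*{The local systems $V_z$}
In this section $E$ is a unitary local system with a hermitian Higgs field $\theta$, that is, a Higgs pair for $\mathrm{GL}_r$. Let $\sigma$ be a simplex with a chosen vertex $v_0$. Let $f:\sigma\to\mathrm{End}(E_\sigma)$ be the affine function with $f(v_0)=0$ and $f(v)=\theta(v_0,v)$. Its values are commuting hermitian operators. Another choice of $v_0$ changes $f$ by subtracting one of these values. If $\dim\sigma<n$, then Lemma \ref{L:restr} gives
\begin{equation}\label{F:triple2}
\sum_{v\in\sigma}\ell_{\sigma,v}f(v)+\sum_{\mu\succ\sigma}w_\mu f(v_\mu)=0,
\end{equation}
where we use the same vertex $v_0$ on each $\mu$.

Let $V_z$ be the local system given by (\ref{F:flow}). Its sections over $\sigma$ are the functions $x\mapsto e^{-zf(x)}c$ with $c\in E_\sigma$. Evaluating at the chosen vertices we identify all the complexes $C^\bullet(V_z)$ with one graded space. The differential is then an entire function of $z$. The pointwise hermitian product of a section of $V_1$ with a section of $V_{-1}$ is constant, so $V_{-1}\simeq\overline V_1^{\vee}$.

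Let $\beta\in C^k(V_z)$, and let $\mu=(v_0,\dots,v_{k+1})$. We denote by $\mu_j$ the facet opposite to $v_j$, and we put $\beta_j:=(-1)^j\beta(\mu_j)$. If $\beta$ is a cocycle, that is, if $\sum\beta_j=0$ for all $\mu$, we define
$$(\theta\wedge\beta)(\mu):=-\sum_jf(v_j)\beta_j.$$

Let us give each $k$-simplex the Lebesgue measure of mass $1/k!$. For real $t$ we define an isomorphism $I_t:C^k(V_{-1})\to C^k(V_t)$ simplex by simplex:
$$I_t(e^fc):=e^{-tf}\Bigl(\int_\sigma e^{(t+1)f}\Bigr)c.$$
It does not depend on the choice of $v_0$. For $\theta=0$ it is the multiplication by $1/k!$. The weighted form of $\nu^k$ in Theorem \ref{T:coh} is $I_1$.

\subsection*{Divided differences}
In this subsection $f$ is a real affine function on an $m$-simplex $\mu$, with values $f_0,\dots,f_m$ at the vertices. For a polynomial $p$ and $s\in\bR$ put
$$\cL_s(p)=\cL^\mu_s(p):=\frac1{2\pi i}\oint\frac{p(\zeta)e^{s\zeta}\,d\zeta}{(\zeta-f_0)\cdots(\zeta-f_m)},$$
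where the contour surrounds all $f_j$. This is the divided difference of $p(\zeta)e^{s\zeta}$ at the points $f_j$. For a face $\tau$ of $\mu$ the Hermite--Genocchi formula \cite{dB} gives
\begin{equation}\label{F:hg}
\cL_s\Bigl(\prod_{v_j\notin\tau}(\zeta-f_j)\Bigr)=s^{\dim\tau}\int_\tau e^{sf}.
\end{equation}

\begin{lem}\label{L:lor}
Let $m\geq2$ and $s>0$. Let $p$ be a complex polynomial of degree at most one with $\cL_s(p)=0$, and let $\bar p$ be the polynomial with conjugate coefficients. Then $\cL_s(p\bar p)\leq0$, with equality only if $p=0$.
\end{lem}

\pf Since $\cL_s(1)>0$, we have $p=a(\zeta-\cL_s(\zeta)/\cL_s(1))$ for some $a\in\bC$. So
$$\cL_s(p\bar p)=-|a|^2D/\cL_s(1),\qquad D:=\cL_s(\zeta)^2-\cL_s(1)\cL_s(\zeta^2).$$
It remains to show that $D>0$. Let $J$ be the operator with $Je_j=f_je_j+e_{j-1}$ in a basis $e_0,\dots,e_m$, where $e_{-1}=0$. Let $M=\exp(sJ)$. By Opitz's formula \cite{dB}, for $i\leq j$ the entry $M_{ij}$ is the divided difference of $e^{s\zeta}$ at $f_i,\dots,f_j$. Hence
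$$D=\cL_s(\zeta-f_m)\cL_s(\zeta-f_0)-\cL_s(1)\cL_s\bigl((\zeta-f_0)(\zeta-f_m)\bigr)=M_{0,m-1}M_{1,m}-M_{0,m}M_{1,m-1}.$$
This is the coefficient of $e_0\wedge e_1$ in $(\Lambda^2M)(e_{m-1}\wedge e_m)$. Now, $\Lambda^2M=\exp(sJ')$, where
$$J'(e_i\wedge e_j)=(f_i+f_j)\,e_i\wedge e_j+e_{i-1}\wedge e_j+e_i\wedge e_{j-1}\qquad(i<j).$$
After adding a scalar to $J'$ all its entries are non-negative. There is a chain of positive entries from $e_{m-1}\wedge e_m$ to $e_0\wedge e_1$. So the exponential series shows that $D>0$. $\square$

\subsection*{The twisted weight-monodromy isomorphism}

\begin{thm}\label{T:tw}
The map $I_1$ induces an isomorphism from $\{\beta\in R^k(V_{-1})\,|\,\theta\wedge\beta=0\}$ to $H^k(\Delta,V_1)$. Moreover, for such $\beta$ the cochain $I_t\beta$ is a cocycle for every $t>-1$.
\end{thm}

\pf \textit{Step 1:} Let $\beta\in C^k(V_{-1})$. On each $(k+1)$-simplex $\mu$ let us choose an orthonormal basis of $E_\mu$ consisting of common eigenvectors of the values of $f$. Each basis vector gives eigenvalues $f_j$ of $f(v_j)$, coordinates $c_j$ of the constant vectors $e^{-f}\beta_j$, a functional $\cL_s$, and a polynomial
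$$p(\zeta):=\sum_jc_j(\zeta-f_j).$$
By definition, all these polynomials vanish if and only if $\beta$ is a cocycle and $\theta\wedge\beta=0$. By (\ref{F:hg}),
\begin{equation}\label{F:stokes}
\cL_s(p)=s^k\sum_jc_j\int_{\mu_j}e^{sf}.
\end{equation}
So for $t>-1$ the cochain $I_t\beta$ is a cocycle if and only if $\cL_{t+1}(p)=0$ for all $p$. This proves the second statement.

\textit{Step 2:} For each simplex $\sigma$ let $h_\sigma$ be the $L^2$-product on the sections of $V_{-1}$ over $\sigma$. The pairing between $V_1$ and $V_{-1}$ satisfies $\langle I_1b,b'\rangle=h_\sigma(b,b')$. Let us endow $C^k(V_1)$ with the positive definite product
$$(\alpha,I_1\beta):=\sum_\sigma w_\sigma\langle\alpha(\sigma),\beta(\sigma)\rangle.$$
Then $I_1\beta$ is orthogonal to the coboundaries if and only if for all $(k-1)$-simplices $\tau$
\begin{equation}\label{F:cocl}
\sum_{\sigma\succ\tau}w_\sigma\,\beta(v_\sigma,\tau)=0.
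\end{equation}
So each cohomology class contains a unique cocycle $I_1\beta$ with $\beta$ satisfying (\ref{F:cocl}). Residue forms satisfy (\ref{F:cocl}). Hence it remains to prove the following: if $I_1\beta$ is a cocycle and (\ref{F:cocl}) holds, then all $p$ vanish and (\ref{F:res}) holds.

For $k\geq n$ there are no $(k+1)$-simplices and (\ref{F:cocl}) is the same as (\ref{F:res}). Let $k=0$. Then the values $b_v=\beta(v)$ satisfy $b_{e_-}=\exp(\theta_e)u_eb_{e_+}$. By (\ref{F:harm}) the sum of $w_e\langle\theta_eb_{e_-},b_{e_-}\rangle$ over all oriented edges is zero. The edges $e$ and $\bar e$ contribute together $w_e\langle\theta_e(1-e^{-2\theta_e})b_{e_-},b_{e_-}\rangle\geq0$. So $\theta_eb_{e_-}=0$ for all $e$, and the claim follows.

\textit{Step 3:} Let $1\leq k<n$. We apply Lemma \ref{L:index} at each $(k-1)$-simplex $\tau$ to the vectors $\beta(v_\sigma,\tau)$ and the product $h_\tau$. We claim that
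\begin{equation}\label{F:bochner}
\sum_\tau Q_\tau=-2^{1-k}\sum_\mu w_\mu\sum_p\cL_2(p\bar p),
\end{equation}
where $p$ runs over the polynomials attached to $\mu$ in Step 1. Note that the terms
$$T_{ij}:=c_i\bar c_j\,\cL_2\bigl((\zeta-f_i)(\zeta-f_j)\bigr)$$
of $\cL_2(p\bar p)$ do not depend on the vertex used to normalize $f$.

Firstly, let us consider the mixed terms of the $Q_\tau$. Let $\tau$ be the face of $\mu$ which omits $v_i$ and $v_j$. It occurs with opposite signs in the boundaries of $(-1)^i\mu_i$ and $(-1)^j\mu_j$. So $\mu$ contributes $-2w_\mu\mathrm{Re}\,h_\tau(\beta_i,\beta_j)$ to $Q_\tau$. By (\ref{F:hg}) this equals $-2^{1-k}w_\mu\sum_p(T_{ij}+T_{ji})$.

Now, let us consider the diagonal terms. Fix a $k$-simplex $\sigma$ and write $\beta(\sigma)=e^fc$. Let $A$ and $B$ be the operators on $E_\sigma$ which act on the common eigenvectors of $f|_\sigma$ by $\cL^\sigma_2(1)$ and $\cL^\sigma_2(\zeta)$. For the facet $\tau$ of $\sigma$ opposite to $v$, formula (\ref{F:hg}) gives
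$$\int_\tau e^{2f}=2^{1-k}\bigl(B-f(v)A\bigr).$$
The key point is that the right side is an affine function of $f(v)$. So we can apply (\ref{F:triple}) and (\ref{F:triple2}) to the total contribution of $\sigma$:
$$2^{1-k}\sum_{v\in\sigma}\ell_{\sigma,v}\bigl\langle(B-f(v)A)c,c\bigr\rangle=-2^{1-k}\sum_{\mu\succ\sigma}w_\mu\bigl\langle(B-f(v_\mu)A)c,c\bigr\rangle.$$
Let $\sigma=\mu_j$. In the basis chosen on $\mu$ the operator $B-f(v_\mu)A$ is diagonal, with eigenvalues $\cL_2^\sigma(\zeta-f_j)=\cL_2^\mu((\zeta-f_j)^2)$. So the term of $\mu$ on the right is $-2^{1-k}w_\mu\sum_pT_{jj}$. This proves (\ref{F:bochner}).

The left side of (\ref{F:bochner}) is a sum of non-positive terms by (\ref{F:cocl}) and Lemma \ref{L:index}. Since $I_1\beta$ is a cocycle, we have $\cL_2(p)=0$ for all $p$. So the right side is a sum of non-negative terms by Lemma \ref{L:lor}. Hence all the terms vanish. The equality cases of the two lemmas give (\ref{F:res}) and $p=0$. $\square$

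\subsection*{Cohomology along the flow}

\begin{cor}\label{C:flow}
We have $\dim H^k(\Delta,V_z)\geq\dim H^k(\Delta,V_1)$ for all $z\in\bC$, with equality for real $z\neq0$.
\end{cor}

\pf By Theorem \ref{T:tw} each cocycle of $C^k(V_1)$ has the form $I_1\beta+d\gamma$, and it extends to a continuous family of cocycles $I_t\beta+d\gamma$ of $C^k(V_t)$. A basis of cocycles stays linearly independent for $t$ near $1$. So for such $t$ the rank of each differential is at most its rank at $t=1$. The minors of the differentials are entire functions, so the same bound holds for all $z\in\bC$. This gives the inequality. For real $z\neq0$ the pair $(E,z\theta)$ is again a Higgs pair, and this gives the opposite inequality. $\square$

\medskip
\noindent\textit{Proof of Theorem \ref{T:coh}:} By Theorem \ref{T:corr} we have $V\simeq V_1$ for a Higgs pair $(E,\theta)$. So (1) is Theorem \ref{T:tw}. For the zero Higgs field the proof of that theorem shows that $R^k(E)\simeq H^k(\Delta,E)$, and that $R^k(E)$ consists of the cocycles satisfying (\ref{F:cocl}).

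Let us define isomorphisms $J_t:C^k(E)\to C^k(V_t)$ by $c\mapsto e^{-tf}(\int_\sigma e^{tf})c$. Let $\beta\in R^k(E)$. Then the polynomial $\sum(\zeta-f(v_j))\beta_j$ is the constant $(\theta\wedge\beta)(\mu)$. So (\ref{F:hg}) and (\ref{F:stokes}) give
\begin{equation}\label{F:chain}
d(J_t\beta)=t\,J_t(\theta\wedge\beta).
\end{equation}
In particular, $J_t(\theta\wedge\beta)$ is a cocycle for $t\neq0$. Letting $t\to0$ we see that $\theta\wedge\beta$ is a cocycle.

Let us check (\ref{F:cocl}) for $\theta\wedge\beta$. Let $\sigma=(v_0,\dots,v_k)$ with $k<n$ and $f(v_0)=0$, and let $\sigma_i$ be the facet opposite to $v_i$. For $\mu\succ\sigma$ we have
$$(\theta\wedge\beta)(v_\mu,\sigma)=-f(v_\mu)\beta(\sigma)+\sum_{i\geq1}(-1)^if(v_i)\beta(v_\mu,\sigma_i).$$
Let us multiply by $w_\mu$ and sum over $\mu$. By (\ref{F:triple2}) the first term gives $\sum_i\ell_{\sigma,v_i}f(v_i)\beta(\sigma)$. By Lemma \ref{L:restr} we have $\sum_\mu w_\mu\beta(v_\mu,\sigma_i)=-(-1)^i\ell_{\sigma,v_i}\beta(\sigma)$. So the total is zero, and $\theta\wedge\beta\in R^{k+1}(E)$.

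Now (\ref{F:chain}) shows that $(R^\bullet(E),t\,\theta\wedge)$ is a complex and that $J_t$ maps it to $C^\bullet(V_t)$. The cone of this map is acyclic for $t=0$, hence for small $t$. It remains to use Corollary \ref{C:flow}. $\square$

\section{Rational connectedness of character varieties}

\subsection*{The torus of a Higgs pair}
The Cartan involution $g\mapsto(g^*)^{-1}$ of $G$ induces an antiholomorphic involution $\iota$ of $\MB(G)$ which preserves the Zariski topology. We will call a point of $\MB(G)$ \textit{unitary} if it comes from $Z^1(K)$.

\begin{prop}\label{P:torus}
For each $x\in\MB(G)$ there are an algebraic torus $T$ and a morphism $\varphi:T\to\MB(G)$ such that
\begin{enumerate}
\item $\varphi(T)$ contains $x$ and $\iota(x)$;
\item $\varphi$ maps the maximal compact subgroup of $T$ to unitary points;
\item $\varphi(T)$ lies in each jump locus which contains $x$.
\end{enumerate}
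\end{prop}

\pf Let $(u,\theta)$ be a Higgs pair of $x$, and let $\theta_e=\sum_\lambda\lambda P_{e,\lambda}$ be the spectral decompositions. Let $\Lambda\subset\bR$ be the subgroup generated by all the eigenvalues, and put $T:=\Hom(\Lambda,\bC^*)$. For $\chi\in T$ let us consider the matrices
$$\tilde\varphi(\chi)_e:=\Bigl(\sum_\lambda\chi(\lambda)P_{e,\lambda}\Bigr)u_e.$$
For $\chi_z(\lambda)=e^{z\lambda}$ we get the cocycle $g(z)$ of (\ref{F:flow}). The subgroup of all $\chi_z$ is Zariski dense in $T$, because no non-trivial character of $T$ is trivial on it. So $\tilde\varphi$ takes values in $Z^1(G)$ and defines $\varphi$.

The cocycles $g(1)$ and $g(-1)$ represent $x$ and $\iota(x)$, which gives (1). If $\chi$ has values of modulus one, then all $\tilde\varphi(\chi)_e$ are unitary, which gives (2). Let $W$ be a representation of $G$ with a $K$-invariant hermitian product. Then $(u,\theta)$ induces a Higgs pair for $\mathrm{GL}(W)$. The cocycles $g$ with $\dim H^k(\Delta,W_g)\geq m$ form an invariant closed subset of $Z^1(G)$, and the jump locus is its image. If the jump locus contains $x$, then this subset contains the closed orbit of $g(1)$. By Corollary \ref{C:flow} it contains all $g(z)$, and hence $\tilde\varphi(T)$. $\square$

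\subsection*{Joining two general points}

\noindent\textit{Proof of Theorem \ref{T:rc}:} Let $\Sigma$ be an intersection of jump loci and $Z$ be an irreducible component of $\Sigma$. Suppose that $x\in Z$ lies on no other component. The set $\varphi(T)$ of Proposition \ref{P:torus} is irreducible, contains $x$ and lies in $\Sigma$. So it lies in $Z$. The maximal compact subgroup is Zariski dense in $T$. Hence $x$ belongs to the Zariski closure of the unitary points of $Z$, and we get (1). We also get $\iota(Z)=Z$.

Let us choose a non-empty smooth affine open subset $U\subset Z$ which meets no other component and is stable under $\iota$. Let $\mathcal G\subset U\times U$ be the graph of $\iota$. A proper closed subvariety of $U\times U$ meets $\mathcal G$ in a nowhere dense subset for the classical topology. Indeed, let $\Phi$ be a regular function on $U\times U$. Then $\Phi(x,\iota(y))$ is holomorphic in $x$ and antiholomorphic in $y$. If it vanishes on an open piece of the diagonal, then its Taylor series there is zero, so $\Phi=0$.

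Let us embed $Z$ in an affine space. The morphisms $\Gm^d\to Z$ given by Laurent polynomials with exponents bounded by $N$ form a scheme of finite type. So the pairs of points which lie in the image of one such morphism form a constructible subset $C_{d,N}\subset Z\times Z$. By Proposition \ref{P:torus} these countably many sets cover $\mathcal G$. By Baire's theorem one of them is Zariski dense. So it contains a non-empty open subset of $Z\times Z$. Finally, two points of $\Gm^d$ lie on a line in $\mathbb A^d$. Hence two general points of $Z$ lie on an irreducible rational curve. $\square$

\medskip
\noindent\textit{Proof of Corollary \ref{C:main}:} By Theorem \ref{T:corr} the maps $(u,\theta)\mapsto(u,t\theta)$, $0\leq t\leq1$, give the retraction in (1). An isolated point is unitary by Theorem \ref{T:rc}. The variety $\MB(\mathrm{SL}_r)$ is defined over $\bQ$, so the automorphisms of $\bC$ permute its isolated points. This gives (2). For (3), let $\rho_z$ be the holonomy of $g(z)$, so that $\rho_1$ is conjugate to $\rho$. For $\gamma\notin\ker\rho$ the function $\rho_z(\gamma)-1$ is entire and non-zero, so it has countably many zeros. Let us choose a purely imaginary $z$ which avoids these zeros for all such $\gamma$. Then $\rho'=\rho_z$ takes values in $K$ and $\ker\rho'\subset\ker\rho$. $\square$

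\begin{rem}
In Corollary \ref{C:main} one cannot replace unitary representations with representations of finite image. Let $\Gamma\subset\mathrm{PGL}_3(\bQ_p)$ be a sufficiently small cocompact arithmetic lattice coming from a definite unitary group over $\bQ$. The quotient of Drinfeld's plane by $\Gamma$ has a projective strictly semi-stable model, and its dual complex is the quotient of the building \cite{Mu}. The embedding $\Gamma\to\mathrm{PU}(3)$ has infinite image. It is an isolated point of $\MB(\mathrm{PGL}_3)$ because $\Gamma$ has property (T).
\end{rem}

\begin{thebibliography}{KKMS}

\bibitem[Be]{Be} V. Berkovich, \textit{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999), 1--84.

\bibitem[Bi]{Bi} D. Birkes, \textit{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971), 459--475.

\bibitem[dB]{dB} C. de Boor, \textit{Divided differences}, Surv. Approx. Theory 1 (2005), 46--69.

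\bibitem[Ca1]{Ca1} D. Cartwright, \textit{Combinatorial tropical surfaces}, arXiv:1506.02023.

\bibitem[Ca2]{Ca2} D. Cartwright, \textit{Excluded homeomorphism types for dual complexes of surfaces}, arXiv:1506.04712.

\bibitem[Co]{Co} K. Corlette, \textit{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988), 361--382.

\bibitem[FL1]{FL1} C. Florentino, S. Lawton, \textit{The topology of moduli spaces of free group representations}, Math. Ann. 345 (2009), 453--489.

\bibitem[FL2]{FL2} C. Florentino, S. Lawton, \textit{Flawed groups and the topology of character varieties}, arXiv:2012.08481.

\bibitem[Ga]{Ga} H. Garland, \textit{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, \textit{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991), 87--103.

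\bibitem[He]{He} S. Helgason, \textit{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[IN]{IN} H. Izeki, S. Nayatani, \textit{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005), 147--188.

\bibitem[KM]{KM} M. Kapovich, J. Millson, \textit{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES 88 (1998), 5--95.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \textit{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KN]{KN} G. Kempf, L. Ness, \textit{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[Ko]{Ko} J. Koll\'ar, \textit{Simple normal crossing varieties with prescribed dual complex}, arXiv:1301.1089.

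\bibitem[Mu]{Mu} G. Mustafin, \textit{Non-Archimedean uniformization}, Mat. Sb. 105 (1978), 207--237.

\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \textit{\"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982), 21--101.

\bibitem[Sa]{Sa} M. Saito, \textit{Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem[Sch]{Sch} G. Schwarz, \textit{The topology of algebraic quotients}, Progr. Math. 80, Birkh\"auser, 1989, 135--151.

\bibitem[SGA6]{SGA6} P. Berthelot, A. Grothendieck, L. Illusie, \textit{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[Sh]{Sh} G. Shuklin, \textit{A Voevodsky motive associated to a log scheme}, arXiv:2209.03720.

\bibitem[Si]{Si} C. Simpson, \textit{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[Siu]{Siu} Y.-T. Siu, \textit{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980), 73--111.

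\bibitem[St]{St} J. Steenbrink, \textit{Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\bibitem[Wa]{Wa} M.-T. Wang, \textit{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. 50 (1998), 249--267.

\end{thebibliography}

\end{document}
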